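# Approximating minimum-distortion embeddings into the line

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $c$ be the least distortion with which a given $n$-point metric embeds into the real line. For an arbitrary metric, we find an embedding of distortion at most $11c^6$ in deterministic polynomial time. Earlier guarantees depended on the spread of the metric or on $n$, and a bound of the form $c^{O(1)}$ was open. For the metric of an unweighted graph, we find an embedding of distortion $O(c\log^7(2c))$ in randomized polynomial time. The previous bound was $O(c^2)$, so the approximation ratio drops from $O(\sqrt n)$ to polylogarithmic. We also give a polynomial-time approximation scheme for Minimum Eccentricity Shortest Path, a problem introduced as a tool for computing line embeddings.

## 1. Introduction

An embedding $f$ of a finite metric space $(X,d)$ into $\mathbb R$ has *distortion* at most $D$ if, after scaling,
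$$d(x,y)\le |f(x)-f(y)|\le D\,d(x,y)\qquad(x,y\in X).$$
We write $c$ for the least possible distortion, $n=|X|$, and $\Delta$ for the ratio of the largest to the smallest nonzero distance.

Babu, Jacob, Kumar and Sandeep [2] recently mapped the parameterized complexity of Minimum Eccentricity Shortest Path (MESP). This problem asks for a shortest path that minimizes the largest distance from a vertex to the path. Dragan and Leitert [8] introduced it in order to approximate $c$: a shortest path of eccentricity $k$ yields an $O(k+1)$-approximation. But $k$ can be of order $c$, so even an exact MESP algorithm guarantees only distortion $O(c^2)$ in this way. We address the embedding problem itself.

### Previous results

**General metrics.** Every metric embeds with distortion $O(n)$ (Matoušek [13]). Bădoiu, Chuzhoy, Indyk and Sidiropoulos [3] obtained distortion $O(\Delta^{3/4}c^{11/4})$ in polynomial time, and $c^{O(1)}$ for weighted trees. Bădoiu, Indyk and Sidiropoulos [5] obtained $(c\log n)^{O(\sqrt{\log\Delta})}$. Nayyeri and Raichel [17] gave a constant-factor approximation whose running time has $c$ in the exponent.

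Matoušek and Sidiropoulos [14] showed that, for embeddings into $\mathbb R^k$ with fixed $k\ge3$, achieving distortion polynomial in the optimum is NP-hard. They left this possibility open for the line and the plane. To my knowledge it has remained open, and no approximation ratio $n^{1-\Omega(1)}$ was known for the line.

**Unweighted graphs.** Bădoiu, Dhamdhere, Gupta, Rabinovich, Räcke, Ravi and Sidiropoulos [4] obtained distortion $O(c^2)$, and hence ratio $O(\sqrt n)$. For unweighted trees they obtained ratio $\tilde O(n^{1/3})$. To my knowledge these remain the best polynomial-time bounds; see also [7]. The exact problem is solvable in time $2^{O(c\log c)}n$ [12].

### New results

**Theorem 1.** Given any $n$-point metric, one can compute an embedding into the line of distortion at most $11c^6$, deterministically and with $O(n^3\log n)$ arithmetic operations. Consequently, minimum line distortion has a polynomial-time $O(n^{5/6})$-approximation.

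**Theorem 2.** Given a connected unweighted graph, a randomized polynomial-time algorithm computes, with high probability, an embedding into the line of distortion $O(c\log^7(2c))$. In particular, it is an $O(\log^7n)$-approximation.

Both bounds have the right form, although I do not claim that the exponents are optimal.

- For general metrics, it is NP-hard to distinguish $c=O(n^{1/3})$ from $c=\Omega(n^{5/12-\varepsilon})$ ([3], as stated in [14, Theorem 3.1]). So the exponent 6 cannot be lowered below $5/4$ unless P = NP.
- For unweighted graphs, Section 5 shows that approximating distortion is at least as hard as approximating bandwidth. Under a standard assumption, this rules out ratio $(\log n)^{1/2-\varepsilon}$.

We also determine the approximability of MESP. The best previous ratio on general graphs was 2 [8].

**Theorem 3.** For every $0<\varepsilon\le1$, MESP has a $(1+\varepsilon)$-approximation running in time $n^{O(1/\varepsilon)}$. Unless FPT = W[2], it has none running in time $g(\varepsilon)n^{O(1)}$ for a computable $g$.

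The three proofs are independent.

## 2. Orders and embeddings

The *length* of a sequence of points is the sum of the distances between consecutive points. A linear order on $X$ defines an embedding that places consecutive points at their true distance. This embedding is noncontracting, by the triangle inequality. Its distortion is at most $D$ if every interval $[x,x']$ of the order has length at most $D\,d(x,x')$. For a graph metric, it suffices to check this for edges $xx'$.

Replacing a noncontracting embedding by the embedding of its order increases no distance. Hence some optimal embedding $f$ comes from an order. We fix such an $f$ for the analysis, so that
$$d(x,y)\le|f(x)-f(y)|\le c\,d(x,y).$$
For an unweighted graph, $f$ may be taken integer-valued and $c$ is an integer. A depth-first order shows that $c\le 2n$.

We assume $n\ge2$ and write $t_+=\max(t,0)$. All implicit constants are absolute.

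## 3. General metrics

The algorithm first finds a comparison rule that is geometrically consistent but possibly not transitive. It then sorts with this rule anyway.

Sorting a tournament by pivoting is familiar from [1], and the length estimate adapts the analysis of nearest insertion in [18]. Orders like the one in Lemma 4 are studied in seriation, where Chepoi and Seston [6] approximate them by a different method.

### The algorithm

**Step 1.** For $\kappa\ge1$, a *$\kappa$-tournament* is an orientation of all pairs of $X$ such that
$$x\to y\to z\quad\Longrightarrow\quad \max\{d(x,y),d(y,z)\}\le\kappa\,d(x,z).$$
The order of $f$ is a $c$-tournament.

The condition says that whenever $\max\{d(x,y),d(y,z)\}>\kappa\,d(x,z)$ for distinct $x,y,z$, the statements $x\to y$ and $z\to y$ have the same truth value. This is a system of $O(n^3)$ two-variable equations modulo 2, solvable in time linear in its size. Only $O(n^3)$ values of $\kappa$ matter. By binary search, compute a $\kappa$-tournament with the least possible $\kappa$. It is in particular a $c$-tournament.

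**Step 2.** List the points in the order in which Prim's algorithm adds them to a minimum spanning tree $T$. Each point $z$ except the first is joined in $T$ to a nearest earlier point $q(z)$.

**Step 3.** Insert the points in this order into a binary search tree, without rebalancing. At a node $p$, the new point $z$ goes left if $z\to p$ and right otherwise. Output the in-order $\prec$ of the search tree.

These steps take $O(n^3\log n)$ operations.

### Analysis

Call two points *related* if they are equal or one is an ancestor of the other in the search tree. On distinct related points, $\prec$ agrees with $\to$. Therefore
$$x\preceq y\preceq z,\ \ y\text{ related to both }x\text{ and }z
\quad\Longrightarrow\quad d(x,y),\,d(y,z)\le c\,d(x,z).\tag{1}$$
If $p$ is the lowest common ancestor of $x\preceq x'$, then the interval $[x,x']$ contains $p$ and lies in the subtree of $p$.

**Lemma 4.** Let $x\prec x'$ have lowest common ancestor $p$. Every $z\in[x,x']$ satisfies $d(z,p)\le c^3d(x,x')$.

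*Proof.* By symmetry, assume $x\preceq z\preceq p$. Let $a$ be the lowest common ancestor of $x$ and $z$, so that $x\preceq a\preceq z$. Applying (1) to the triples $(a,z,p)$, $(x,a,p)$ and $(x,p,x')$ gives
$$d(z,p)\le c\,d(a,p)\le c^2d(x,p)\le c^3d(x,x').\qquad\square$$

**Lemma 5.** Suppose $q$ was inserted before $z$. If $y$ is related to $z$ and lies in the closed interval between $q$ and $z$, then $d(y,z)\le c^2d(q,z)$.

*Proof.* By symmetry, assume $q\prec z$, and let $p$ be their lowest common ancestor. Since $q$ is earlier than $z$, we have $p\ne z$. So $z$ is in the right subtree of $p$.

The point $y$ is in the subtree of $p$ and is related to $z$. Hence $p\preceq y\preceq z$. Applying (1) to $(p,y,z)$ and $(q,p,z)$ gives $d(y,z)\le c\,d(p,z)\le c^2d(q,z)$. $\square$

**Proof of Theorem 1.** Fix $x\prec x'$. Put $r=d(x,x')$ and $S=[x,x']$, and let $p$ be the lowest common ancestor of $x$ and $x'$. Thus $p$ is the earliest point of $S$.

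Start with the sequence $(x,x')$. Add the other points of $S$ in their order of insertion, keeping the sequence sorted by $\prec$. Adding a point increases the length by at most twice its distance to either of its two neighbors. In particular, if $p\notin\{x,x'\}$, adding $p$ costs at most $2cr$, by (1).

Consider any other added point $z$. Both of its neighbors in the current sequence are related to it. Otherwise, the lowest common ancestor of $z$ and that neighbor would lie strictly between them and would already be in the sequence.

Let $y$ be the neighbor on the same side of $z$ as $q(z)$. The earlier point $q(z)$ cannot lie strictly between $y$ and $z$, because it too would already be in the sequence. So Lemma 5 applies, and adding $z$ costs at most $2c^2d(q(z),z)$.

By Lemma 4, $d(q(z),z)\le d(p,z)\le c^3r$. Hence the pairs $\{q(z),z\}$ under consideration are distinct edges of $T$ with both ends in
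$$Y=\{y:d(y,p)\le2c^3r\}.$$
The path through $Y$ in the order of $f$ has length at most $c\operatorname{diam}Y\le4c^4r$. Deleting those edges from $T$ and adding this path leaves a connected spanning graph. Since $T$ is a minimum spanning tree, the deleted edges have total length at most $4c^4r$.

The length of $S$ is therefore at most
$$r+2cr+2c^2\cdot4c^4r\le11c^6r.$$

For the ratio in terms of $n$, return the better of this embedding and one of distortion $O(n)$. The ratio is $O(\min\{c^5,n/c\})=O(n^{5/6})$.

For completeness, here is a polynomial-time construction of the latter embedding. A *$j$-component* is a component of the graph joining points at distance at most $2^j$. Order a $j$-component $K$ by concatenating its recursively ordered $(j-1)$-components, in the order in which a depth-first traversal of a minimum spanning tree of $K$ first meets them. Only the at most $n-1$ levels at which components merge require work.

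The new steps have total length at most twice the weight of that tree plus twice the sum of the diameters of the subcomponents. This is at most $4\cdot2^j|K|$. By induction, $K$ has length at most $8\cdot2^j|K|$. Two points at distance in $(2^{j-1},2^j]$ share a $j$-component, so the distortion is at most $16n$. $\square$

## 4. Unweighted graphs

Let $G=(V,E)$ be connected. We split $V$ into a sequence of blocks so that every edge stays within two consecutive blocks and every block has a short traversal. The proof has three main steps.

1. We bound the traversal length of a block by its size and by cut weights in an auxiliary hypergraph.
2. A linear program finds a pseudometric in which every ball contains few vertices and little weighted hyperedge length.
3. A Gaussian rounding turns these bounds for balls into bounds for intervals of the line.

The last two steps are carried out on slabs of size polynomial in $c$. This is why the loss depends on $\log c$ rather than $\log n$.

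The linear program is a penalized variant of spreading metrics [10]. The moment calculation follows Feige's method for bandwidth [11]. The hypergraph is a deterministic analogue of clustering by exponential shifts [15].

### 4.1 Slabs

If $c=1$, replace it by 2. Let $s$ be the leftmost vertex under $f$. The algorithm tries all $O(n^2)$ choices of $(c,s)$, each with a polynomial time limit, and returns the best order found. We analyze the correct choice. Put
$$h(v)=d(s,v),\qquad \lambda=\lceil\log_2c\rceil+1,\qquad H=24c\lambda^2,\qquad W=8c\lambda,\qquad M=10cH.$$
Note that $\lambda\ge2$ and $\log M=\Theta(\lambda)$.

Because of $f$, a set of diameter $D$ has at most $cD+1$ vertices. We also have
$$f(u)\le f(v)\quad\Longrightarrow\quad d(u,v)\le h(v)-h(u)+c.\tag{2}$$
Indeed, a shortest $s$–$v$ path contains a vertex $y$ with $|f(y)-f(u)|\le c/2$. Then $d(u,y)\le c/2$ and $d(y,v)=h(v)-h(y)\le h(v)-h(u)+c/2$. This is the observation that links line embeddings to shortest paths of small eccentricity [4, 8].

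Group consecutive level sets of $h$ into *slabs* $X_1,X_2,\dots$, each with between $H$ and $2H$ levels. If there are fewer than $H$ levels, use one slab. Put $N_i=|X_i|\ge2$. By (2) and the size bound above:

- each slab has diameter at most $3H$, and $N_i\le3cH+1$;
- a union of $O(1)$ consecutive slabs has diameter $O(H)$;
- if $j\ge i+2$, then $f$ puts all of $X_i$ before all of $X_j$.

If there is more than one slab, then every $N_i\ge H$.

### 4.2 A hypergraph that measures traversal length

Given a family of sets $C\subseteq V$ with weights $w_C>0$, let $\operatorname{cut}(U)$ be the total weight of the sets that meet both $U$ and $V\setminus U$.

**Lemma 6.** In polynomial time one can construct a weighted family of sets, called *clusters*, with the following properties.

(a) Every cluster induces a connected subgraph and lies within two consecutive slabs.

(b) Every prefix $U$ of the order of $f$ has $\operatorname{cut}(U)\le W$.

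(c) If $U\subset U'$ and $B=U'\setminus U$ has diameter $O(H)$, one can find in polynomial time an ordering of $B$ of length
$$O(\lambda)\cdot\big(\operatorname{cut}(U)+\operatorname{cut}(U')+\lambda|B|+c\lambda\big).$$

*Proof.* Let $r^*$ be the power of two in $[c\lambda,2c\lambda)$. For each of the at most $2\lambda$ scales $r=1,2,4,\dots,r^*$, define
$$p_r(x,v)=\frac{(1+1/r)^{-d(x,v)}}{\sum_u(1+1/r)^{-d(x,u)}},\qquad
\bar p_r(x,v)=\big(p_r(x,v)-2^{-6\lambda}\big)_+.$$
Since $p_r(x,v)\le2^{-d(x,v)/r}$, the function $\bar p_r(x,\cdot)$ is supported at distance less than $6\lambda r$ from $x$.

A ball of radius $(j+1)r$ has at most $3c(j+1)r$ vertices, and $cr\le2^{3\lambda-2}$. So the mass lost in passing from $p_r(x,\cdot)$ to $\bar p_r(x,\cdot)$ is at most
$$\sum_{j\ge6\lambda}3c(j+1)r\,2^{-j}=3cr(6\lambda+2)2^{1-6\lambda}\le(9\lambda+3)8^{-\lambda}<\tfrac12.$$
Thus $\frac12\le\sum_v\bar p_r(x,v)\le1$.

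For each pair $(r,v)$, take as clusters the at most $n$ distinct nonempty sets $\{x:\bar p_r(x,v)>\theta\}$ with $\theta>0$. The weight of such a cluster is $r$ times the length of the interval of values $\theta$ that define it. The total weight of the clusters meeting a set $B$ is then
$$\operatorname{cov}(B)=\sum_r r\sum_v\max_{x\in B}\bar p_r(x,v).$$

Along an edge, the denominator of $p_r$ changes by a factor of at most $1+1/r$. So moving $x$ one step toward $v$ does not decrease $p_r(x,v)$, and each cluster is connected. Its diameter is less than $12\lambda r^*<H$. This proves (a).

For adjacent $x,y$, we have $p_r(y,v)\ge(1+1/r)^{-2}p_r(x,v)\ge(1-2/r)p_r(x,v)$. Summing over $v$ and over the scales gives
$$\sum_{C\ni x}w_C\le 2r^*\le4c\lambda,\qquad \sum_{C\ni x,\ C\not\ni y}w_C\le4\lambda.\tag{3}$$

For (b), put $t=\max f(U)$. A cluster crossing $U$ contains an edge leaving $U$, so it contains a vertex $x$ with $f(x)\in(t-c,t]$. All such vertices lie on one walk of length at most $c$. A cluster meeting this walk either contains its first vertex or is entered at some step. By (3), these clusters weigh at most $4c\lambda+4\lambda c=W$.

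For (c), fix a rooted spanning tree of $G$. A cluster contained in $B$ either contains the root, or contains a vertex of $B$ but not its parent. Every other cluster meeting $B$ crosses $U$ or $U'$. Hence
$$\operatorname{cov}(B)\le\operatorname{cut}(U)+\operatorname{cut}(U')+4c\lambda+4\lambda|B|.$$

Let $Z_r$ be a maximal subset of $B$ with pairwise distances at least $12\lambda r$. The functions $\bar p_r(x,\cdot)$ for $x\in Z_r$ have disjoint supports. Therefore $\sum_r r|Z_r|\le2\operatorname{cov}(B)$.

Join each point of $B$ to a point of $Z_1$ within distance $12\lambda$. For $r<r^*$, join each point of $Z_r$ to a point of $Z_{2r}$ within distance $24\lambda r$. Join $Z_{r^*}$ by a star, whose edges have length $O(H)=O(\lambda r^*)$. This connects $B$ with total length $O(\lambda)(|B|+\operatorname{cov}(B))$. A depth-first order of a spanning tree of this graph has at most twice that length. $\square$

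### 4.3 A pseudometric for each slab

Add two formal points $a,b$, and put
$$\Omega=V\cup\{a,b\},\qquad \Omega_i^-=\{a\}\cup\bigcup_{j\le i-2}X_j,\qquad \Omega_i^+=\{b\}\cup\bigcup_{j\ge i+2}X_j.$$
The next lemma is the central step. It shows that the minimizer of one global objective satisfies bounds in every ball.

**Lemma 7.** For each $i$, one can compute in polynomial time a pseudometric $\delta_i$ on $\Omega$, with closed balls $B_i(x,\rho)$, that has the following properties.

(a) We have $\delta_i\le N_i$ everywhere, and $\delta_i(u,v)\le c$ for $uv\in E$. The sets $\Omega_i^-$ and $\Omega_i^+$ have $\delta_i$-diameter zero, and $\delta_i(a,b)\ge N_i/2$.

(b) For all $x\in\Omega$ and $\rho\ge1$, $\;|X_i\cap B_i(x,\rho)|\le20\rho$.

(c) For all $x\in\Omega$ and $\rho\ge1$,
$$\sum_{C\subseteq B_i(x,\rho)}w_C\operatorname{diam}_{\delta_i}(C)=O(W\lambda\rho).$$

*Proof.* Write $N=N_i$. Call the following subsets of $\Omega$ *links*:

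- each edge of $G$, with length $c$;
- $\Omega_i^-$ and $\Omega_i^+$, each with length $0$;
- $\Omega$, with length $N$;
- each cluster $C$, with a variable length $\ell_C\ge0$.

A *chain* from $u$ to $v$ is a sequence $u=x_0,\dots,x_k=v$ together with $k$ distinct links, the $j$th of which contains $x_{j-1}$ and $x_j$. Its length is the sum of the lengths of these links. Let $\delta_\ell(u,v)$ be the least length of such a chain. Equivalently, $\delta_\ell$ is the largest pseudometric in which each link has diameter at most its length.

A *demand* is a tuple $(u,v,R,\alpha)$. We use the demand $(u,v,R,R^{-2})$ for each unordered pair of distinct vertices $u,v\in X_i$ and each power of two $R$ with $1\le R\le N$. We also use the demand $(a,b,N,2)$. Over $\ell\ge0$, minimize
$$\frac1W\sum_Cw_C\ell_C+\sum_{(u,v,R,\alpha)}\alpha\,\big(R-\delta_\ell(u,v)\big)_+ .$$
By the second description of $\delta_\ell$, this is a linear program of polynomial size. Its variables are $\ell$, a pseudometric, and the penalties. Take an optimal $\ell$, and set $\delta_i=\delta=\delta_\ell$. All of (a) except its last inequality is immediate.

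*Optimality conditions.* Each penalty is the maximum of $0$ and the finitely many affine functions $\alpha(R-\operatorname{length}(P))$, where $P$ ranges over chains from $u$ to $v$. The subgradients of such a maximum are the convex combinations of the gradients of the functions that attain it. So the subgradient condition at the minimum gives, for each demand, a nonnegative flow on chains from $u$ to $v$, with the following properties.

- **(F1)** The flow of a demand uses only shortest chains of length at most $R$. Its value is at most $\alpha$, and it equals $\alpha$ if $\delta(u,v)<R$.
- **(F2)** The total flow $y_C$ through a cluster $C$ is at most $w_C/W$, with equality if $\ell_C>0$.

*Comparison with the optimal embedding.* For $S\subseteq X_i$, define
$$\varphi(v)=|\{u\in S:f(u)\le f(v)\}|,\qquad \varphi(a)=0,\qquad\varphi(b)=|S|.$$
Write $\operatorname{osc}_L\varphi=\max_L\varphi-\min_L\varphi$. On each link $L$ of fixed length, $\operatorname{osc}_L\varphi$ is at most that length. For $\Omega_i^\pm$, this follows from the ordering of the slabs under $f$. The sublevel sets of $\varphi$ in $V$ are prefixes of the order of $f$. Lemma 6(b) therefore gives
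$$\sum_Cw_C\operatorname{osc}_C\varphi=\sum_{j=0}^{|S|-1}\operatorname{cut}(\{v\in V:\varphi(v)\le j\})\le W|S|.$$

A shortest chain $P$ from $u$ to $v$ satisfies
$$|\varphi(u)-\varphi(v)|\le\delta(u,v)+\sum_{\text{clusters }C\text{ of }P}\operatorname{osc}_C\varphi.$$
Let $\mathcal D$ be any set of demands with $\delta(u,v)<R$. Summing this inequality over their flows and using (F1) and (F2), we obtain
$$\sum_{(u,v,R,\alpha)\in\mathcal D}\alpha\big(|\varphi(u)-\varphi(v)|-\delta(u,v)\big)
\le\sum_Cy_C\operatorname{osc}_C\varphi\le|S|.\tag{4}$$

*End of the proof of (a).* If $\delta(a,b)<N$, apply (4) with $S=X_i$ and the single demand $(a,b,N,2)$. This gives $2(N-\delta(a,b))\le N$.

*Proof of (b).* Let $S=X_i\cap B_i(x,\rho)$ and $m=|S|$, and assume $m\ge1$. Let $R$ be the power of two in $(2\rho,4\rho]$. If $R>N$, then $m<4\rho$.

Otherwise, apply (4) to the demands of scale $R$ between points of $S$. The average of $|\varphi(u)-\varphi(v)|$ over these pairs is $(m+1)/3$. Hence
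$$R^{-2}\binom m2\Big(\frac{m+1}3-R\Big)\le m,
\qquad\text{that is,}\qquad (m-1)\Big(\frac{m+1}3-R\Big)\le2R^2.$$
If $m\ge5R$, the last left side is at least $8R^2/3$, a contradiction. So $m<5R\le20\rho$.

*Proof of (c).* Write $B=B_i(x,\rho)$. We have $\operatorname{diam}_\delta C\le\ell_C$, and (F2) gives $w_C\ell_C=Wy_C\ell_C$. So it suffices to show that $\sum_{C\subseteq B}y_C\ell_C=O(\lambda\rho)$.

On a shortest chain, the clusters contained in $B$ have total length at most $2\rho$. This is because the subchain from the first such cluster to the last is a shortest chain between two points of $B$. In particular, the demand $(a,b,N,2)$ contributes at most $4\rho$.

Now consider a pair demand of scale $R$ that contributes to the sum. By (F1), its endpoints lie in $B_i(x,\rho+R)$ and are at distance at most $R$ from each other. Its contribution is at most $R^{-2}\min\{2\rho,R\}$. We count these demands using (b).

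- If $R\ge\rho$, there are at most $(40R)^2$ of them.
- If $R<\rho$, there are at most $40\rho\cdot20R$ of them.

In both cases the scale $R$ contributes $O(\rho)$. There are $O(\lambda)$ scales. $\square$

### 4.4 Gaussian rounding

After identifying points at distance zero, $(\Omega,\delta_i)$ has at most $2+3(3cH+1)\le M$ points. Its diameter is at most $N_i\le M$.

**Lemma 8.** Let $(Y,\delta)$ be a metric space with at most $M$ points and diameter at most $M$. One can sample a centered Gaussian vector $(\Gamma(x))_{x\in Y}$ with the following properties.

(a) $\operatorname{Var}(\Gamma(x)-\Gamma(y))=O(\lambda)\,\delta(x,y)^2$.

(b) Suppose $Q\subseteq Y$ is nonempty and $D=\delta(x,Q)\ge1$. Then $\Gamma(x)=\sigma\xi+\zeta$, where $\sigma\ge D/(2\ln M)$ is deterministic and $\xi$ is a standard Gaussian independent of $(\zeta,\Gamma|_Q)$.

*Proof.* For each power of two $R$ with $1\le R\le M$, define vectors in $\mathbb R^Y$ by
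$$u_x(v)=M^{-2\delta(x,v)/R},\qquad \bar u_x(v)=(u_x(v)-1/M)_+,\qquad \psi^R_x=\bar u_x/\|\bar u_x\|_2.$$
With independent standard Gaussian vectors $\gamma_R\in\mathbb R^Y$, put
$$\Gamma(x)=\sum_R\frac R{\ln M}\langle\gamma_R,\psi_x^R\rangle.$$

We have $\|u_x\|\ge1$ and $\|u_x-\bar u_x\|\le M^{-1/2}\le\frac12$. Hence $\|\bar u_x\|\ge\|u_x\|/2$. With $t=2\delta(x,y)(\ln M)/R$, we also have $\|\bar u_x-\bar u_y\|\le\|u_x-u_y\|\le(e^t-1)\|u_x\|$. Consequently,
$$\|\psi_x^R-\psi_y^R\|\le\min\Big\{2,\frac{2\|\bar u_x-\bar u_y\|}{\|\bar u_x\|}\Big\}\le\min\{2,4(e^t-1)\}\le8t.$$
Each of the $O(\lambda)$ scales thus contributes at most $(16\,\delta(x,y))^2$ to the variance. This proves (a).

For (b), choose the scale $R\in(D/2,D]$. Each vector $\psi_y^R$ is supported at distance less than $R/2$ from $y$. So the support of $\psi_x^R$ is disjoint from that of $\psi_y^R$ for every $y\in Q$. Take $\xi=\langle\gamma_R,\psi_x^R\rangle$ and $\sigma=R/\ln M$. $\square$

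Sample such a vector $\Gamma_i$ for each $\delta_i$, independently, and regard it as a function on $\Omega$. Define
$$T_i=|\Gamma_i(b)-\Gamma_i(a)|,\qquad
F_i(x)=\operatorname{dist}\big(\Gamma_i(x)-\Gamma_i(a),\,2T_i\mathbb Z\big),\qquad F=\sum_iF_i.$$
Thus $F_i$ folds $\Gamma_i$ into $[0,T_i]$. It equals $0$ on $\Omega_i^-$ and $T_i$ on $\Omega_i^+$, and its increments are at most those of $\Gamma_i$ in absolute value.

For a suitable $\Lambda=\Theta(\lambda)$ and an absolute constant $\eta>0$, each of the following events has probability at least $0.999$:
$$\mathcal L_i:\ |\Gamma_i(x)-\Gamma_i(y)|\le\Lambda\,\delta_i(x,y)\ \text{ for all }x,y;
\qquad \mathcal T_i:\ T_i\ge\eta N_i/\lambda.$$
For $\mathcal L_i$, use Lemma 8(a), the Gaussian tail bound, and a union bound over $M^2$ pairs. For $\mathcal T_i$, use Lemma 8(b) with $x=b$ and $Q=\{a\}$, together with $\delta_i(a,b)\ge N_i/2\ge1$.

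Folding preserves anticoncentration. The sum of a unimodal density over an arithmetic progression of step $2T$ is at most its maximum plus $1/(2T)$. So a Gaussian of standard deviation $\sigma$, folded into $[0,T]$, has density at most $1/\sigma+1/T$.

Suppose that $a,b\in Q$ and $D=\delta_i(x,Q)\ge1$. Then $\Gamma_i|_Q$ determines $T_i$, and $D\le N_i$. Lemma 8(b) therefore gives:
$$\text{on }\mathcal T_i,\text{ the conditional density of }F_i(x)\text{ given }\Gamma_i|_Q\text{ is }O(\lambda/D).\tag{5}$$

We handle vertices and clusters together as *items*. An item $e$ has a location $x_e$, a radius $r_e\ge1$ and a mass $\mu_e$. The items of slab $i$ are:

- each vertex $v\in X_i$, with location $v$, radius 1 and mass 1;
- each cluster $C$ with $D_i(C):=\operatorname{diam}_{\delta_i}C>0$, with any fixed vertex of $C$ as its location, radius $\max\{1,D_i(C)\}$, and mass $w_C\min\{1,D_i(C)\}/(W\lambda)$.

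For a cluster item, $\mu_er_e=w_CD_i(C)/(W\lambda)$. So for $y\in\Omega$ and $\rho\ge1$, Lemma 7(b) and (c), the latter with radius $2\rho$, give
$$\sum_{e:\ \max\{r_e,\,\delta_i(x_e,y)\}\le\rho}\mu_er_e=O(\rho).$$
Here and below, sums over $e$ range over the items of slab $i$. The maximum in this formula always lies in $[1,M]$. Taking $\rho=M$, or splitting into dyadic ranges, we get
$$\sum_e\mu_er_e=O(M),\qquad \sum_e\frac{\mu_er_e}{\max\{r_e,\delta_i(x_e,y)\}}=O(\lambda).\tag{6}$$

Define the *load* of slab $i$ at $t\in\mathbb R$ by
$$A_i(t)=\sum_{e:\ |F(x_e)-t|\le5\Lambda r_e}\mu_e.$$

**Lemma 9.** For some $K=O(\lambda^4)$, every slab satisfies $\Pr[\mathcal T_i\text{ and }\sup_tA_i(t)>K]\le0.001$.

*Proof.* Condition on all $\Gamma_j$ with $j\ne i$, so that $F-F_i$ is a fixed function. Call $e$ *active at $t$* if $|F(x_e)-t|\le10\Lambda r_e$, and let $A^+(t)$ be the total active mass. If $A_i(t_0)>K$, then $A^+>K$ on an interval of length $10\Lambda$ around $t_0$.

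Fix $t$ and items $e_1,\dots,e_k$, not necessarily distinct. Put $Q_j=\{a,b,x_{e_1},\dots,x_{e_{j-1}}\}$. The values $\Gamma_i|_{Q_j}$ determine whether $\mathcal T_i$ holds and whether $e_1,\dots,e_{j-1}$ are active. On $\mathcal T_i$, the conditional probability that $e=e_j$ is active is at most
$$O(\lambda^2)\,\frac{r_e}{\max\{r_e,\delta_i(x_e,Q_j)\}}
\le O(\lambda^2)\sum_{y\in Q_j}\frac{r_e}{\max\{r_e,\delta_i(x_e,y)\}}.$$
This follows from (5) if $\delta_i(x_e,Q_j)\ge r_e$, and is trivial otherwise. Multiply the right side by $\mu_e$ and sum over $e$. By (6), the result is at most $(j+1)J$, for some $J$ with $1\le J=O(\lambda^3)$.

Now expand $A^+(t)^k$, apply the conditional bound for $j=k,k-1,\dots,2$, and sum over the items in that order. The first item is active on an interval of values of $t$ of length $20\Lambda r_{e_1}$. Therefore
$$\mathbb E\Big[\mathbf 1_{\mathcal T_i}\int A^+(t)^k\,dt\Big]
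\le20\Lambda\Big(\sum_e\mu_er_e\Big)\big((k+1)J\big)^{k-1}
=O(\Lambda M)\big((k+1)J\big)^{k-1}.$$
Take $K=2(k+1)J$. By Markov's inequality, the probability in the lemma is $O(M2^{-k})$. This is at most $0.001$ for $k=\lceil\log_2M\rceil+O(1)$, and then $K=O(\lambda^4)$. $\square$

Call slab $i$ *bad* if $\mathcal L_i$ fails, $\mathcal T_i$ fails, or $\sup_tA_i(t)>K$. This event has probability at most $0.003$ and can be tested in polynomial time.

A set that lies within two consecutive slabs and has positive $\delta_i$-diameter must meet $X_{i-1}\cup X_i\cup X_{i+1}$. Hence all items of slab $i$ are located in $X_{i-2}\cup\dots\cup X_{i+2}$. On this union, $F_j$ is constant whenever $|j-i|\ge4$. Adding a constant to $F$ does not change $\sup_tA_i(t)$. So whether slab $i$ is bad depends only on $\Gamma_{i-3},\dots,\Gamma_{i+3}$, and each bad event shares variables with at most 12 others.

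We use the theorem of Moser and Tardos [16]. Suppose that $m$ events are determined by independent variables, that each has probability at most $p$ and shares variables with at most $D\ge1$ others, and that $ep(D+1)\le1$. Then repeatedly resampling the variables of an event that occurs reaches an outcome avoiding all the events, after at most $m/D$ resamplings in expectation.

Since $e\cdot0.003\cdot13<1$, we obtain in expected polynomial time an outcome with no bad slab. The bounds above are needed only up to constant factors, so polynomially many bits of precision suffice for the sampling.

### 4.5 Proof of Theorem 2

Fix an outcome with no bad slab. A set within two consecutive slabs has positive $\delta_i$-diameter for at most four indices $i$. Hence
$$|F(u)-F(v)|\le4\Lambda c\quad(uv\in E),\qquad \operatorname{osc}_CF\le4\Lambda\max_iD_i(C).\tag{7}$$

For $v\in X_j$, we have $\sum_{i\le j-2}T_i\le F(v)\le\sum_{i\le j+1}T_i$. If there is more than one slab, then every $T_i\ge\eta H/\lambda=\Omega(\Lambda c)$. It follows that
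$$\text{the preimage under }F\text{ of an interval of length }O(\Lambda c)\text{ lies in }O(1)\text{ consecutive slabs.}\tag{8}$$

**Claim.** Every interval $[t,t+\Lambda]$ contains a point $\tau$ with $\operatorname{cut}(\{F\le\tau\})=O(c\lambda^6)$.

*Proof.* Choose $\tau$ uniformly in the interval. Consider a cluster $C$ that crosses $\{F\le\tau\}$ for some such $\tau$. Let $i$ maximize $D_i(C)$, and let $e$ be the item of $C$ in slab $i$. By (7),
$$|F(x_e)-t|\le4\Lambda D_i(C)+\Lambda\le5\Lambda r_e.$$
So $e$ is counted in $A_i(t)$. Again by (7), $C$ crosses with probability at most $\min\{1,4D_i(C)\}$. Its expected contribution to the cut is thus at most $4W\lambda\mu_e$.

Since $C$ is connected, it contains a vertex with $F$-value in $[t-4\Lambda c,\,t+\Lambda]$. By (8), only $O(1)$ indices $i$ arise. The expected cut is therefore $O(W\lambda K)=O(c\lambda^6)$. $\square$

For each integer $k$, choose $\tau_k\in[5k\Lambda c,\,5k\Lambda c+\Lambda]$ to minimize $\operatorname{cut}(\{F\le\tau_k\})$. Define the blocks
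$$V_k=\{v\in V:\tau_k<F(v)\le\tau_{k+1}\}.$$
We have $4\Lambda c\le\tau_{k+1}-\tau_k\le6\Lambda c$. The blocks have the following properties.

- By (7), every edge lies within one block or joins two consecutive blocks.
- By (8), the union of two consecutive blocks has diameter $O(H)$.
- Every block has $O(cK)=O(c\lambda^4)$ vertices. Indeed, it meets $O(1)$ slabs, its $F$-values are covered by $c$ intervals of length $10\Lambda$, and each such interval receives at most $K$ vertices of each slab.

By the claim and Lemma 6(c), each block has an ordering of length $O(c\lambda^7)$. Concatenate these orderings. The interval between the endpoints of an edge then has length at most $2\cdot O(c\lambda^7)+O(H)=O(c\lambda^7)$. By Section 2, this bounds the distortion.

Stopping a run at twice the bound on its expected time, and repeating it $O(\log n)$ times, gives success with high probability in polynomial time. $\square$

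## 5. Hardness for unweighted graphs

**Proposition 10.** An $\alpha(n)$-approximation for the line distortion of unweighted graphs gives an $8\alpha(n^2)$-approximation for the bandwidth of connected graphs.

*Proof.* Let $G$ have $n\ge2$ vertices and bandwidth $b$. Form $G'$ by replacing every vertex with a clique of size $n$ and joining the cliques of adjacent vertices completely.

List the cliques in an optimal bandwidth order. A clique, together with the step to the next one, has length less than $2n$. So $G'$ has distortion at most $2n(b+1)\le4nb$.

Conversely, take a noncontracting embedding of $G'$ that expands distances by a factor of at most $D$. Order the vertices of $G$ by their leftmost copies. If adjacent vertices are $j$ positions apart, the $j+1$ cliques from one to the other lie in an interval of length $2D$. Thus $(j+1)n\le2D+1$, and $j\le2D/n$. Substituting $D\le4nb\,\alpha(n^2)$ finishes the proof. $\square$

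Dubey, Feige and Unger [9] proved that the bandwidth of caterpillars is NP-hard to approximate within any constant. They also proved that ratio $\gamma\sqrt{\log n/\log\log n}$, for a sufficiently small constant $\gamma>0$, would give quasipolynomial-time algorithms for NP. By Proposition 10, both statements hold for the line distortion of unweighted graphs.

Together with Theorem 2, this shows that the best ratio achievable in randomized polynomial time is $(\log n)^{\Theta(1)}$, unless NP has randomized quasipolynomial-time algorithms.

## 6. An approximation scheme for MESP

**Proof of Theorem 3.** We subsample the layered dynamic program of [8]. Fix an integer $0\le R<n$ and endpoints $s,t$. Put
$$D=d(s,t),\qquad k=\lfloor\varepsilon R\rfloor,\qquad q=2k+1,\qquad m=\lceil D/q\rceil,\qquad l_j=\min\{jq,D\}.$$
We seek vertices $x_0=s,x_1,\dots,x_m=t$ such that:

1. $d(s,x_j)=l_j$ for all $j$, and $d(x_j,x_{j+1})=l_{j+1}-l_j$ for $j<m$;
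2. every vertex is within distance $R+k$ of some $x_j$.

Suppose a shortest $s$–$t$ path has eccentricity at most $R$. Its vertices at the levels $l_j$ satisfy both conditions, because every vertex of the path is within distance $k$ of one of them. Conversely, any solution extends to a shortest $s$–$t$ path of eccentricity at most $R+k\le(1+\varepsilon)R$.

Given condition 1, condition 2 for a vertex $v$ involves only the indices $j$ with $|l_j-d(s,v)|\le R+k$. These indices are consecutive. Since $q\ge\varepsilon R$, there are at most $2(R+k)/q+2\le2/\varepsilon+4$ of them.

So every constraint involves $O(1/\varepsilon)$ consecutive variables, each with at most $n$ values. A left-to-right dynamic program that remembers the last $O(1/\varepsilon)$ values solves the system in time $n^{O(1/\varepsilon)}$. Try all $s,t$, and return the path found for the least successful $R$. This $R$ is at most the optimum.

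Finally, a $(1+\varepsilon)$-approximation with $\varepsilon=1/(R+1)$ decides whether the optimum is at most $R$. That problem is W[2]-hard with parameter $R$ [8], which proves the last statement. $\square$
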